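# Stable Implosions in the Classical Evolution of the Compressible Euler Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nonempty open set of smooth, spherically symmetric data for the three-dimensional Euler equations of a monatomic gas leads to an implosion in classical evolution. The data have positive density and pressure, may have variable entropy, and can be arbitrarily close in amplitude to a gas at rest. No self-similar profile is used. This disproves, in spherical symmetry and in the $C^k$ topology for every $3\le k\le\infty$, the strong-solution part of the implosion censorship conjecture of Cicortas, Rodnianski and Sandine. We also show that each of these implosions is a limit of shock singularities which form earlier, outside its sonic cone. The proof rests on a monotonicity formula for a third derivative of the solution.

## 1. Introduction

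We study a monatomic ideal gas in $\mathbb R^3$. Its density $\rho>0$, velocity $\xi$ and pressure $p>0$ obey

$$
D_t\rho+\rho\,\nabla\cdot\xi=0,\qquad \rho\,D_t\xi+\nabla p=0,\qquad D_tp+\tfrac53\,p\,\nabla\cdot\xi=0, \tag{1.1}
$$

where $D_t=\partial_t+\xi\cdot\nabla$. The speed of sound is $c=\sqrt{5p/(3\rho)}$, and the entropy need not be constant. All solutions in this paper are spherically symmetric, and from now on $\xi$ is the radial velocity.

Two kinds of breakdown of smooth solutions are known. In shock formation the gradient becomes infinite while the solution stays bounded. In an implosion the solution itself becomes infinite. Shocks form for open sets of data. The known implosions from smooth data with positive pressure are built on self-similar profiles, and all available evidence indicates that these are unstable [2, 9]. The purpose of this paper is to show that implosion nevertheless occurs for an open set of data.

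### 1.1. Causal Structure

The ingoing and outgoing characteristics solve $\dot r=\xi-c$ and $\dot r=\xi+c$. We write $\gamma_R(t)$ for the ingoing characteristic with $\gamma_R(0)=R$. The data on the closed ball $\bar B_R$ determine a smooth solution on

$$
\mathcal D_R=\{0\le t<T(R),\ r\le\gamma_R(t)\},
$$

where $T(R)$ is maximal subject to $\gamma_R>0$. Suppose that $\gamma_R(t)\to0$ and $\rho\to\infty$ as $t\to T(R)$. Then $(T(R),0)$ is a *classical implosion* in the terminology of [9], and $\gamma_R$ is its *sonic cone*.

As in [9], classical evolution means a maximal globally hyperbolic development (MGHD) of the data. An MGHD does not stop at the first singular time, since a singularity does not affect points outside its causal future. MGHDs need not be unique in general [1, 10]. For our data on a ball, we will prove uniqueness among spherically symmetric developments.

### 1.2. Stable Implosions

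Cicortas, Rodnianski and Sandine [9] proved that the known isentropic self-similar implosions are unstable to shock formation, under perturbations that are small below a regularity threshold $A$ of the profile. They then proposed the *implosion censorship conjecture*. For strong solutions it makes two assertions:

- the classical evolution of generic regular data contains no implosion;
- every classical implosion can be removed by an arbitrarily small perturbation of the data.

They suggested isentropic spherically symmetric flow as the first case to consider. Both assertions fail in that case, and they also fail when the entropy varies.

**Theorem 1.1** (Rough version of Theorem 3.2). *Consider smooth data on a ball which satisfy the pointwise inequalities of Definition 3.1. These data, and all $C^3$-close smooth spherically symmetric data, develop a classical implosion at a point $(T_*,0)$. Throughout its sonic cone,*
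$$
(T_*-t)^{-1/25}\lesssim\rho\lesssim(T_*-t)^{-3/2}.
$$

An explicit example, for small $\lambda>0$ and on a ball of radius slightly less than $1$, is

$$
c=(1-r^2)^{-\lambda/2},\qquad \rho=c^3,\qquad p=\tfrac35c^5,\qquad \xi=-r\big(3(c-1)+\lambda\big). \tag{1.2}
$$

Our second result describes the rest of the development.

**Theorem 1.2** (Rough version of Theorem 3.3). *Every ingoing characteristic from the ball that lies outside the sonic cone ends in a gradient blow-up with bounded amplitude, at a positive radius and before time $T_*$. These shock points converge to the implosion point as the characteristic approaches the cone.*

**Corollary 1.3** (Rough version of Corollary 3.5). *Within spherical symmetry, with constant or variable entropy, the implosion censorship conjecture for strong solutions is false in $C^k$ for every $3\le k\le\infty$.*

**Remark 1.4** (Scope). We treat only dimension three, the adiabatic index $5/3$, and spherically symmetric perturbations. By Theorem 1.2 our implosions are never the first singularity in time. In a weak solution, an earlier shock may enter the sonic cone and alter the flow there. We make no claim about the weak-solution part of the conjecture. We do not prove asymptotic self-similarity, and we do not claim that the exponents in Theorem 1.1 are sharp.

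### 1.3. Discussion of the Proof

We introduce scale-invariant derivatives $D_\pm$ along the characteristics, and quantities $x$ and $y$ which measure ingoing and outgoing compression. For isentropic flow they obey the closed system

$$
D_-x=2(x^2-y),\qquad D_+y=2(x-y^2).
$$

Ingoing characteristics that start near the center reach it, while those that start with $x>1$ focus first. We show that the borderline characteristic ends in an implosion. There are two difficulties.

First, an outgoing shock could form and cut off the center by a Cauchy horizon. The second equation excludes this as long as $x\ge0$. However, focusing at the center loses derivatives, and the sign of $x$ is not propagated by itself. For the linearization at a gas at rest, the quantity that is transported to the center is $r^{-2}(D_++1)(D_++2)x$. We find a nonlinear version $Z$ of this third derivative whose evolution has a source term of the right sign (Lemma 2.3). Integration along outgoing characteristics then recovers the signs of the lower derivatives. The result is an invariant region with no smallness condition on the acoustic waves.

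Second, the singularity at the center could have bounded amplitude. We exclude this by a pointwise criterion: if $rp^{a}$, for a fixed power $a$, is small at one point of an ingoing characteristic, then that characteristic reaches the center regularly. The criterion must fail at every point of the borderline characteristic, and this forces blow-up at a power rate.

Theorem 1.2 follows from the positivity of the surface gravity, in the sense of [9]. Neighboring characteristics separate on a logarithmic scale, so only one of them can end at the implosion point.

Riccati equations along characteristics go back to Lax [13]. Our commutator computation is a characteristic decomposition in the spirit of [14]. Invariant regions for first derivatives of radial flows appear in [4]. The closure of the system above reflects the classical projective symmetry of the monatomic gas; see [17].

### 1.4. Comparison with the Weak Cosmic Censorship Conjecture

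In spherically symmetric scalar field collapse, singularities form for an open set of data [6], and censorship says that generically they are hidden [7]. Theorems 1.1 and 1.2 show the same pattern in our class, with the inequalities of Definition 3.1 in the role of a trapping criterion. They suggest that implosion censorship for strong solutions should concern only implosions at the first singular time. We do not settle that version.

### 1.5. Other Implosion Results and their Stability

Continuous self-similar implosions were constructed in [11]. Smooth ones were constructed by Merle, Raphaël, Rodnianski and Szeftel [16], and then in [3, 18], with stability up to finite codimension. The smooth implosions of Chen, Shkoller and Vicol [5] are radially stable among data whose pressure vanishes at the center. The radial stability of Guderley's imploding shock is proved in [8]. We know of no earlier open set of smooth three-dimensional data with positive pressure, even in a symmetry class, that has been shown to implode.

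The following observation is not used below. On the sonic cone of a smooth isentropic self-similar flow, the inequalities that we propagate force $2<A<3$, which places $C^3$ above the threshold of [9]. In his numerical study, Biasi [2] found a first similarity exponent in three dimensions whose profile is smooth up to the sonic cone but has no smooth continuation to infinity. That profile is a natural candidate for the asymptotics of our solutions.

## 2. Formulations of the System

### 2.1. Scale-Invariant Variables

We set

$$
f=p^{1/5},\qquad S=\log(c/f),\qquad m=-\xi/c,\qquad \Omega=rf,\qquad \mu=\int_0^r f^3\,r'^2\,dr'.
$$

Here $S$ is a function of the entropy, and $m$ is the inward Mach number. The system (1.1) becomes

$$
3D_t\log f=-\partial_r\xi-2\xi/r,\qquad D_t\xi=-3c^2\partial_r\log f,\qquad D_tS=0. \tag{2.1}
$$

Since $f^3$ obeys the continuity equation, $D_t\mu=0$. Thus $S$ is a function of $\mu$ which is fixed by the data. We put

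$$
s_j=\Omega^{3j}\,\frac{d^jS}{d\mu^j},\qquad s=|s_1|+|s_2|+|s_3|,
$$

so that $s_1=r\partial_rS$. The main unknowns and vector fields are

$$
x=\frac{r\partial_rf}{f}+\frac{\xi-r\partial_r\xi}{3c},\qquad 
y=\frac{r\partial_rf}{f}-\frac{\xi-r\partial_r\xi}{3c},\qquad 
D_\pm=\frac rc\,(D_t\pm c\,\partial_r). \tag{2.2}
$$

From (2.1) we obtain

$$
\begin{aligned}
D_+\log r&=1-m, & D_-\log r&=-1-m,\\
D_+\log f&=m+x, & D_-\log f&=m-y,\\
D_+\xi&=-c(m+3x), & D_-\xi&=c(m-3y),\\
D_+m&=m+3x-m(m+x+s_1),\quad & D_-m&=3y-m-m(m-y-s_1),
\end{aligned} \tag{2.3}
$$

as well as $D_\pm S=\pm s_1$ and $D_\pm\mu=\pm\Omega^3$. In particular, $D_+\log\Omega=1+x$ and $D_-\log\Omega=-1-y$.

**Lemma 2.1.** *We have $[D_-,D_+]=aD_++bD_-$, where $a=2x-y-1+s_1$ and $b=2y-x-1+s_1$. Moreover,*

$$
D_-x=2x^2-2y+\tfrac12s_1(3x+y),\qquad D_+y=2x-2y^2-\tfrac12s_1(x+3y). \tag{2.4}
$$

*Proof.* For $r>0$ the commutator has the form $aD_++bD_-$. Applying it to $t$ and to $\log r$, and using (2.3), gives
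$$a+b=x+y-2+2s_1,\qquad a-b=3(x-y).$$
Applying it to $\log\Omega$ and to $\xi$ gives
$$
\begin{aligned}
D_-x+D_+y&=3(x-y)+ax-by,\\
D_-x-D_+y&=2xy+(s_1-1)(x+y)+ax+by.
\end{aligned}
$$
Solving these linear equations proves the lemma. ∎

### 2.2. Commuted Equations

Where $x,y>-1$, we use $\pm\log\Omega$ as the parameter along characteristics. We define

$$
E_+=\frac{D_+}{1+x},\qquad E_-=\frac{D_-}{1+y},\qquad X=\frac{2x}{1+x},\qquad Y=\frac{2y}{1+y},
$$
$$
\alpha=1-X,\qquad \beta=1-Y,\qquad U=E_+X,\qquad V=E_+U.
$$

Thus $E_\pm\Omega=\pm\Omega$. The values $x=0,1,\infty$ correspond to $X=0,1,2$.

Give $U$ weight one, $V$ weight two, and $X,Y,s_1,s_2,s_3$ weight zero. The symbol $\mathcal E_j$ denotes a universal polynomial in these variables, of weight at most $j$, in which every monomial contains some $s_i$ and at least one of $X,Y,U,V$. These terms vanish for isentropic flow.

**Lemma 2.2.** *The following equations hold:*

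$$
\begin{aligned}
E_-X&=\beta(1+\alpha^2)-2\alpha+\mathcal E_0=X^2-Y(1+\alpha^2)+\mathcal E_0,\\
E_+Y&=2\beta-\alpha(1+\beta^2)+\mathcal E_0=X(1+\beta^2)-Y^2+\mathcal E_0,\\
E_-U&=(2-3\alpha\beta)U+\alpha+\alpha^3-2\beta+\mathcal E_1,\\
E_-V&=(2-4\alpha\beta)V+3\beta U^2+(4\alpha\beta-1-6\alpha^2)U-2\alpha+\beta(4-\alpha^2-\alpha^4)+\mathcal E_2.
\end{aligned} \tag{2.5}
$$

*Proof.* The first two lines are (2.4), rewritten using $1/(1+x)=1-X/2$ and $x/(1+x)=X/2$.

Since $[E_-,E_+]\log\Omega=0$, we have $[E_-,E_+]=h(E_++E_-)$ for a function $h$. Lemma 2.1 gives
$$
h=\frac a{1+y}-\frac{D_-x}{(1+x)(1+y)}=-\alpha\beta+s_1\frac{2-x-y}{2(1+x)(1+y)}.
$$
The last fraction is a polynomial in $X$ and $Y$. Now apply
$$E_-(E_+F)=E_+(E_-F)+h(E_+F+E_-F)$$
with $F=X$ and then with $F=U$. In doing so, use $E_+\alpha=-U$, the second line of (2.5) for $E_+\beta=-E_+Y$, and
$$E_+s_j=3js_j+(1-X/2)s_{j+1}.$$
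In both computations the terms in $\beta^2$ cancel outside the error terms, and the last two lines result. ∎

### 2.3. The Monotonicity Formula

We define

$$
\begin{aligned}
z&=U+X-6X^2,\\
Z&=E_+z+2z-X^2=V+(3-12X)U+2X-13X^2,\\
\Theta&=U+4X+4m.
\end{aligned}
$$

For a smooth solution, $f$, $c$ and $\xi/r$ are smooth functions of $(t,r^2)$. Hence $x/r^2$ and $y/r^2$ are smooth up to $r=0$, and $x-y=O(r^3)$. Also $E_+(r^2g)=2r^2g+O(r^3)$ for smooth $g$. Therefore $X,Y,z,Z$ are smooth multiples of $r^2$, and at the center

$$
Y=X+O(r^3),\qquad z=3X+O(r^3),\qquad Z=12X+O(r^3),\qquad \mu/\Omega^3\to\tfrac13. \tag{2.6}
$$

Throughout, $C$ denotes an absolute constant and $\delta>0$ is a sufficiently small absolute constant.

**Lemma 2.3.** *Consider a point with $r>0$ at which*
$$0\le X\le1,\qquad 0\le Y\le\tfrac34,\qquad z\ge0,\qquad Z\ge0,\qquad s\le\delta X.$$

*(a) We have $E_-(Z/\Omega^2)\ge0$.*

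*(b) If $m\ge0$, then $\Theta\ge3X+4m$ and $E_-\Theta\le(-1+3X+3Y+Cs)\,\Theta$.*

*Proof.* (a) Substituting (2.5) gives

$$
E_-Z=(2-4\alpha\beta)Z+(1-Y)P+YQ+\mathcal E_2, \tag{2.7}
$$

where

$$
\begin{aligned}
P&=3U^2-(7X+6X^2)U+18X^2-9X^3+11X^4,\\
Q&=(17-12X-6X^2)U+18X+31X^2-39X^3+12X^4.
\end{aligned}
$$

Apart from $\mathcal E_2$, the expression $E_-Z-(2-4\alpha\beta)Z$ is affine in $Y$. It therefore suffices to check (2.7) at $Y=0$ and $Y=1$.

Completing the square, we find for $0\le X\le1$ that
$$
P\ge\tfrac12U^2+\tfrac1{10}X^2(131-174X+74X^2)\ge\tfrac12U^2+3X^2.
$$

In $Q$, the coefficient of $U$ lies in $[-X,17]$, and the remaining terms are at least $18X$. Note that $z\ge0$ implies $U\ge-X$. If $U\le0$, it follows that $Q\ge X$. If $U\ge0$, then $Q\ge18X-XU$, and
$$XYU\le\tfrac1{16}U^2+4X^2Y^2\le\tfrac1{16}U^2+3XY.$$
In both cases $YQ\ge XY-\frac1{16}U^2$. Since $1-Y\ge\frac14$, we conclude that
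$$
(1-Y)P+YQ\ge\tfrac1{16}(U^2+X^2+XY).
$$

Next, $2-4\alpha\beta=-2+4(Y+X\beta)\ge-2+X$. Finally, $|V|\le Z+C(|U|+X)$, so
$$
|\mathcal E_2|\le Cs\,(X+Y+|U|+U^2+Z)\le C\delta\,(U^2+X^2+XY+XZ).
$$
For small $\delta$ we obtain $E_-Z\ge-2Z$, which is (a).

(b) The lower bound follows from $U+X\ge0$. By (2.5) and (2.3),
$$
\begin{aligned}
E_-(U+X)&=(2-3\alpha\beta)(U+X)-3X+X^2-X^3-XY+2X^2Y+\mathcal E_1,\\
3E_-X&=3X^2-6Y+6XY-3X^2Y+\mathcal E_0,\\
4E_-m&\le6Y-4m+4mY+4sm.
\end{aligned}
$$
Adding these and using $2-3\alpha\beta\le-1+3X+3Y$ gives
$$
E_-\Theta\le(-1+3X+3Y)\Theta-4XY+Cs(\Theta+Y).
$$
The term $CsY$ is absorbed by $-4XY$. ∎

### 2.4. Local Theory

We use the following form of the classical theory of symmetric hyperbolic systems [12], [15, Chapter 2].

**Lemma 2.4.** *Let smooth spherically symmetric data with $\rho,p>0$ be given on $\bar B_{R_1}$. For each $R\in(0,R_1]$ there is a unique maximal smooth solution on $\mathcal D_R$, and these solutions agree on overlaps.*

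*(a) If $T(R)<\infty$ and $\inf\gamma_R>0$, then one of $\rho^{\pm1}$, $p^{\pm1}$, $\xi$, or their spatial gradients, is unbounded on $\mathcal D_R$.*

*(b) If $t_1<T(R)$, then $T(R')>t_1$ for $R'$ near $R$, and $\gamma_{R'}\to\gamma_R$ uniformly on $[0,t_1]$ as $R'\to R$.*

*Proof.* Extend the data to $\mathbb R^3$, solve locally, and restrict. In the energy estimates on the balls $\{r\le\gamma_R(t)\}$, the boundary flux has a favorable sign, because $\gamma_R'=\xi-c$ is the smallest characteristic speed. This gives uniqueness.

If all the quantities in (a) are bounded, the same estimates bound every Sobolev norm, since the radii are bounded below. We can then extend the solution from a time close to $T(R)$ and continue it. This proves (a).

In (b) only $R'>R$ needs an argument. The $H^3$ norms of the slices of $\mathcal D_R$ are bounded for $t\le t_1$. If the solution extends slightly beyond $\gamma_R$ at one such time, then it obeys a comparable bound on a sufficiently thin extension. Local existence continues it for a fixed time step, and finitely many steps pass $t_1$. The convergence of $\gamma_{R'}$ is continuous dependence for an ODE. ∎

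## 3. Main Theorems

The equations express $x,y,z,Z$ at $t=0$ in terms of the data.

**Definition 3.1.** Smooth, isentropic, spherically symmetric data on $\bar B_{R_1}$ with $\rho,p>0$ are *admissible* if $x>1$ at $r=R_1$ and, on all of $[0,R_1]$,
$$
-\frac\xi r>0,\qquad \frac x{r^2}>0,\qquad \frac y{r^2}>0,\qquad \frac z{r^2}>0,\qquad \frac Z{r^2}>0,\qquad m<2,\qquad y<\frac13 .
$$

Below, the constants in $\lesssim$ and $\simeq$ may depend on the datum but not on $R$.

**Theorem 3.2.** *Every admissible datum has a $C^3(\bar B_{R_1})$ neighborhood $\mathcal U$, in the space of all smooth spherically symmetric data $(\rho,\xi,p)$, with the following property. For each datum in $\mathcal U$ there is $R_*\in(0,R_1)$ such that $T_*:=T(R_*)$ is finite and $\gamma_{R_*}(t)\to0$ as $t\to T_*$. Throughout $\mathcal D_{R_*}$,*
$$
(T_*-t)^{-1/25}\lesssim\rho\lesssim(T_*-t)^{-3/2},\qquad p\simeq\rho^{5/3},\qquad \gamma_{R_*}(t)\simeq(T_*-t)\,c .
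$$

**Theorem 3.3.** *Consider a datum in $\mathcal U$.*

*(a) For $R\in(R_*,R_1]$ we have $T(R)<T_*$, and $\gamma_R$ ends at a radius $r_R>0$. The solution is bounded on $\mathcal D_R$, while $\partial_rp\to+\infty$ and $\partial_r\xi\to-\infty$ along $\gamma_R$.*

*(b) As $R\downarrow R_*$, we have $(T(R),r_R)\to(T_*,0)$.*

*(c) The set $\mathcal A=\bigcup_{R<R_1}\mathcal D_R$ is a globally hyperbolic development of the data on the open ball $B_{R_1}$. It contains every spherically symmetric such development.*

**Proposition 3.4.** *For small $\lambda>0$, the data (1.2) are admissible on $\bar B_{R_1}$, where $\lambda R_1^2/(1-R_1)=3/2$. On this ball they are within $O(\lambda|\log\lambda|)$ of the state $(\rho,\xi,p)=(1,0,\frac35)$ in $L^\infty$.*

**Corollary 3.5.** *Consider the smooth spherically symmetric data on $\mathbb R^3$ with $\rho,p>0$ that equal $(1,0,\frac35)$ outside $B_2$. For $3\le k\le\infty$, the set of such data having an MGHD with a classical implosion has nonempty interior in the $C^k$ topology. The same holds within the isentropic data.*

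### 3.1. The Invariant Region

Inequalities at $r=0$ are understood after dividing by the power of $r$ to which both sides vanish. Given an admissible datum, choose $\epsilon>0$ and $0<\eta<\frac1{20}$ so that at $t=0$,

$$
\epsilon\Omega^2<1,\qquad X>\epsilon\Omega^2,\qquad z>3\epsilon\Omega^2,\qquad Z>12\epsilon\Omega^2,\qquad \mu>3\eta\,\Omega^3. \tag{3.1}
$$

By (2.2), the functions $r^{-2}(r\partial_r)^jx$ and $r^{-2}(r\partial_r)^jy$, for $j\le2$, depend continuously in $L^\infty$ on the data in $C^3$. By $D_+=2r\partial_r+D_-$ and (2.5), so do $z/r^2$ and $Z/r^2$. We may therefore choose $\mathcal U$ so that (3.1) and the inequalities of Definition 3.1 hold throughout $\mathcal U$.

For $1\le j\le3$ we have $|(r\partial_r)^jS|\lesssim r^2\|\nabla S\|_{C^2}$, and $\mu\simeq r^3$ at $t=0$. After shrinking $\mathcal U$, we may thus assume that
$$|d^jS/d\mu^j|\le\tfrac13\,\delta\epsilon\eta^3\mu^{2/3-j},\qquad j=1,2,3.$$
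Consequently, at all times,

$$
\mu\ge\eta\,\Omega^3\quad\Longrightarrow\quad s\le\delta\epsilon\,\Omega^2. \tag{3.2}
$$

Fix a datum in $\mathcal U$.

**Lemma 3.6.** *On every $\mathcal D_R$ with $R\le R_1$, we have:*

*(I1) $X>\epsilon\Omega^2$, $\;0<Y<\frac12+\frac X4$, and $\mu>\eta(3-X)\Omega^3$;*

*(I2) $z>3\epsilon\Omega^2$ and $Z>12\epsilon\Omega^2$ wherever $X\le1$;*

*(I3) $U>5$ wherever $X\ge1$.*

*Proof.* The inequalities hold at $t=0$. For (I3), note that $z>0$ means $U>6X^2-X$. Suppose that they hold for $t<t_0$, where $0<t_0<T(R)$. By compactness, it suffices to prove them at $t_0$.

The non-strict form of (I1) holds up to $t_0$. Since $X<2$, (3.2) gives $s\le\delta\epsilon\Omega^2\le\delta X$. Also $\Omega$ decreases along ingoing characteristics, so $\epsilon\Omega^2<1$. From $\beta\ge(1+\alpha)/4$ and (2.5) we get

$$
E_-X\ge\tfrac14-\tfrac74\alpha-C\delta\ge\tfrac1{20}\qquad\text{wherever }X\ge\tfrac9{10}. \tag{3.3}
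$$

*The top-order inequality.* Take a point at time $t_0$ with $X\le1$. By (3.3), the earlier part of the ingoing characteristic through it lies in $\{X<1\}$. Lemma 2.3(a) applies along this curve and gives $Z>12\epsilon\Omega^2$ at our point. Continuity along the same curve gives $z\ge3\epsilon\Omega^2$. If the point is at the center, all the remaining inequalities now follow from (2.6).

*The remaining inequalities for $r>0$.* Suppose that one of them becomes an equality at time $t_0$. In each case we show that the difference of its two sides has a positive derivative along a characteristic. This is impossible, because the difference is positive at earlier times.

1. Suppose $z=3\epsilon\Omega^2$ and $X\le1$. Then
$$E_+(z-3\epsilon\Omega^2)=Z+X^2-12\epsilon\Omega^2>0.$$
Nearby earlier points of the outgoing characteristic have $X<1$, since $E_+X=z+5>0$ when $X=1$. This proves (I2), and also (I3) where $X=1$.

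2. Suppose $U=5$ and $X>1$. Here $-1\le\alpha\le0\le\beta\le1$, so $E_-U\ge10-2-2-C\delta>0$.

3. Suppose $X=\epsilon\Omega^2$. Then $X<1$, and
$$E_+(X-\epsilon\Omega^2)=z+6X^2-3\epsilon\Omega^2>0.$$

4. Suppose $Y=0$. Then $E_+Y\ge2X-C\delta X^2>0$.

5. Suppose $Y=\frac12+\frac X4$. Then
$$16\,E_+\big(\tfrac12+\tfrac X4-Y\big)\ge4U+4-16X+5X^2-X^3-C\delta .$$
For $X\le1$ we have $U\ge6X^2-X$, so the right side is at least
$$4-20X+28X^2-C\delta\ge\tfrac37-C\delta.$$
For $1\le X\le2$ we have $U\ge5$, so it is at least $4-C\delta$.

6. Suppose $\mu=\eta(3-X)\Omega^3$. Then
$$E_+\big(\mu/\Omega^3-\eta(3-X)\big)=1-\tfrac X2+\eta(U+3X-9).$$
For $X\le1$ this is at least $\frac12-9\eta>0$, because $U\ge-X$. For $1\le X\le2$ it is at least $1-\frac X2+\eta(3X-4)>0$. ∎

From now on we may use (3.3), as well as

$$
x\ge0,\qquad 0\le y<1,\qquad s\le\delta\epsilon\,\Omega^2\le\delta X .
$$

### 3.2. Estimates along Characteristics

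Along ingoing characteristics we use the parameter $\tau=-\log\Omega$, so that $E_-=d/d\tau$ and $\int s\,d\tau\le\delta$. Let $N=c-\xi=c(1+m)$. By (2.3),

$$
D_-N=c\,(2y-s_1),\qquad E_-\log N=\frac Y{1+m}+O(s). \tag{3.4}
$$

Thus $N$ is increasing along ingoing characteristics, up to a bounded factor.

**Lemma 3.7.** *Let $R\le R_1$.*

*(a) On $\mathcal D_R$ we have $0\le m\le2$ and $1\lesssim f\simeq c\simeq N\simeq\rho^{1/3}$. The function $f$ is nondecreasing in $r$ and along outgoing characteristics. Also, $T(R)<\infty$.*

*(b) We have $\gamma_R\to0$ if and only if $\tau\to\infty$ along $\gamma_R$. If $\gamma_R\not\to0$, then $f$ is bounded on $\mathcal D_R$.*

*(c) If $\gamma_R\to0$, then $r/c\simeq T(R)-t$ along $\gamma_R$, and throughout $\mathcal D_R$,*
$$
X<\tfrac9{10},\qquad r\partial_r\log(r/c)\ge\tfrac1{12},\qquad 0\le r\partial_r\log f\le1. \tag{3.5}
$$

*Proof.* (a) By (2.3), $D_-m\ge0$ when $m=0$, and $D_-m=5y-6+2s_1<0$ when $m=2$. So $0\le m\le2$. The entropy is transported, which gives the comparisons. By (3.4), $N\gtrsim1$, and hence $\gamma_R'=-N$ gives $T(R)<\infty$. The monotonicity follows from $2r\partial_r\log f=x+y$ and $D_+\log f=m+x$.

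(b) By (2.3), $E_-\log r$ and $E_-\log f$ are bounded. So if $\tau$ is bounded on $\gamma_R$, then $1/r$ and $f$ are bounded there, and $f$ is bounded on $\mathcal D_R$ by (a). If $\tau\to\infty$, then $r\lesssim\Omega\to0$.

(c) Along $\gamma_R$, (3.4) gives
$$
\frac d{dt}\frac rN=-1-\frac{2y-s_1}{(1+m)^2}\in[-4,-\tfrac12].
$$
Since $r/N\to0$, the first claim follows.

Every ingoing characteristic in $\mathcal D_R$ reaches the center, so $\tau\to\infty$ on each of them. If $X\ge\frac9{10}$ somewhere, then (3.3) would drive $X$ beyond $2$. Hence $X<\frac9{10}$, that is, $x<\frac9{11}$. The other bounds follow from $y<1$ and
$$r\partial_r\log(r/c)=1-\tfrac12(x+y)-s_1.\qquad∎$$

The next lemma is the regularity criterion at the center. We set
$$H=\Omega^{1/2}f^{36}.$$

**Lemma 3.8.** *Let $R\le R_1$.*

*(a) On $\mathcal D_R$ we have $X+Y\lesssim H$.*

*(b) If $f$ and $x$ are bounded on $\mathcal D_R$, then $\gamma_R\to0$.*

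*(c) There is $h_0>0$, independent of $R$, with the following property. If $H<h_0$ at one point of $\gamma_R$, then $f$ is bounded on $\mathcal D_R$ and $\gamma_R\to0$.*

*Proof.* We begin with an observation. Let $G$ be $H$ or $\Omega$, so that $E_+G\ge G/2$. *If $X\le KG$ on $\{X\le1\}$ for some $K\ge1$, then $X+Y\lesssim KG$ everywhere.*

To see this, trace an outgoing characteristic back to the center or to $t=0$. If we start from a point with $X>1$, we meet either a point with $X=1$ or an initial point with $X>1$. There $KG\gtrsim1$. Since $G$ increases along the curve, $X<2\lesssim KG$ at our starting point. Thus $X\lesssim KG$ everywhere, and
$$E_+Y\le3X\lesssim K\,E_+G.$$
As $Y\lesssim G$ at the center and at $t=0$, integration proves the observation.

(a) On $\{X\le1\}$ we combine Lemma 2.3(b) with the inequalities
$$
3X\le\tfrac12+\tfrac92X^2,\qquad X^2\le E_-X+2Y+Cs,\qquad Y\le3E_-\log N+Cs .
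$$
The last two come from (2.5) and (3.4). We obtain
$$
E_-\log\Theta\le E_-\Big(\tfrac12\log\Omega+\tfrac92X+36\log N\Big)+Cs .
$$
By (3.3), an ingoing characteristic traced backward from $\{X\le1\}$ stays in that set. At $t=0$ we have $\Theta\lesssim r\lesssim H$. Integration gives $X\le\Theta\lesssim H$ on $\{X\le1\}$, and the observation completes the proof.

(b) We let $C_R$ denote constants that depend on $R$. By (a), $X+Y\le C_R\Omega^{1/2}$, which is integrable in $\tau$. Lemma 2.3(b) now gives $\Theta\le C_R\Omega$ on $\{X\le1\}$. On $\{X>1\}$ we have $\Omega\ge1/C_R$ and $m\le2$. With the observation, this yields $X+Y+m\le C_R\Omega$ everywhere. Since $f$ and $x$ are bounded,
$$x+y+m+s\le C_R\,r.$$
The first derivatives of the solution are determined by

$$
\partial_r\log f=\frac{x+y}{2r},\qquad \partial_rS=\frac{s_1}r,\qquad \frac\xi r=-\frac{cm}r,\qquad \partial_r\xi=\frac\xi r-\frac{3c(x-y)}{2r}, \tag{3.6}
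$$

so they are bounded. By Lemma 2.4(a), $\inf\gamma_R=0$. As $\gamma_R$ is decreasing, $\gamma_R\to0$.

(c) Let $\tilde H=\Omega^{1/2}N^{36}\simeq H$. By (a) and (3.4), $|E_-\log N|\le K\tilde H$, with $K$ independent of $R$. Hence
$$E_-\log\tilde H\le-\tfrac12+36K\tilde H.$$
Once $\tilde H\le1/(144K)$ on an ingoing characteristic, $\tilde H$ decays at least like $e^{-\tau/4}$. From then on, $N$ changes by at most a bounded factor.

Suppose that $H<h_0$ at $(t_0,\gamma_R(t_0))$. Since $H$ increases in $r$, the same holds on the whole slice $t=t_0$ of $\mathcal D_R$. For small $h_0$, the preceding argument applies to every ingoing characteristic leaving that slice. So for $t\ge t_0$ the function $f$ is bounded and $X\lesssim h_0$, which gives $X<1$. The part $t\le t_0$ of $\mathcal D_R$ is compact. Part (b) finishes the proof. ∎

### 3.3. Formation of the Implosion

*Proof of Theorem 3.2.* Call $R$ *regular* if $H<h_0$ somewhere on $\gamma_R$. By Lemma 3.8(c), this is equivalent to the statement that $\gamma_R\to0$ and $f$ is bounded on $\mathcal D_R$.

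Small radii are regular, because $H\to0$ as $r\to0$. The regular radii form an open set by Lemma 2.4(b). By the equivalent description, every radius below a regular one is regular. Radii near $R_1$ are not regular, because there $X>1$ at $t=0$, contrary to (3.5). So the regular radii form an interval $(0,R_*)$ with $R_*<R_1$. We write $\gamma_*=\gamma_{R_*}$.

Every point of $\mathcal D_{R_*}$ with $0<r<\gamma_*(t)$ lies on a regular characteristic. Thus $X\le\frac9{10}$ on $\mathcal D_{R_*}$, and $x$ is bounded there. If $\gamma_*\not\to0$, then $f$ would be bounded by Lemma 3.7(b), and Lemma 3.8(b) would give a contradiction. Hence $\gamma_*\to0$.

Since $R_*$ is not regular, $H\ge h_0$ at every point of $\gamma_*$. By Lemma 3.7(c), on $\gamma_*$ we have
$$\Omega=rf\simeq(T_*-t)f^2,\qquad H\simeq(T_*-t)^{1/2}f^{37}.$$
As $\Omega\lesssim1$, it follows that

$$
(T_*-t)^{-1/74}\lesssim f(t,\gamma_*(t))\lesssim(T_*-t)^{-1/2}. \tag{3.7}
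$$

It remains to show that $f$ is comparable across each time slice. By monotonicity in $r$ and compactness, it suffices to prove $f(t,0)\gtrsim f(t,\gamma_*(t))$ for $t\ge T_*/2$.

Let $\gamma_R$ be the ingoing characteristic that ends at $(t,0)$, and put $t'=2t-T_*$. At time $t'$, Lemma 3.7(c) gives $r/c\simeq T_*-t$ on both $\gamma_R$ and $\gamma_*$. By (3.5), the two radii are comparable, and therefore so are the two values of $f$. Applying (3.4) along $\gamma_R$, we get
$$
f(t,0)\gtrsim f(t',\gamma_R(t'))\simeq f(t',\gamma_*(t')).
$$
Along $\gamma_*$ we have $|\frac d{dt}\log f|\le2c/r\lesssim(T_*-t)^{-1}$. So $f$ changes there by a bounded factor between $t'$ and $t$, which proves the claim.

The theorem now follows from (3.7), Lemma 3.7, and $\frac3{74}>\frac1{25}$. ∎

### 3.4. Shock Formation in the Exterior

*Proof of Theorem 3.3.* (a) Let $R>R_*$. Since $f$ is unbounded near $(T_*,0)$, we have $T(R)\le T_*$. Suppose that $T(R)=T_*$.

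Then for every $R'\in[R_*,R]$ we have $T(R')=T_*$, and $f$ is unbounded on $\mathcal D_{R'}$. By Lemma 3.7(b), $\gamma_{R'}\to0$ and $\tau\to\infty$ along $\gamma_{R'}$. By Lemma 3.7(c), $r/c\simeq T_*-t$ on both $\gamma_R$ and $\gamma_*$, and (3.5) holds on $\mathcal D_R$. Hence

$$
\gamma_R(t)\lesssim\gamma_*(t). \tag{3.8}
$$

On the other hand, let $J=\partial_{R'}\log\gamma_{R'}(t)>0$. Differentiating $\gamma_{R'}'=-N$ in $R'$ gives
$$\frac d{dt}\log J=\frac Nr-\partial_rN.$$
By (2.3), $r\partial_rN=c(m+2x-y+s_1)$. Therefore $D_-\log J=1-2x+y-s_1$. Using (2.4) and $x<\frac9{11}$, we obtain
$$
D_-\big(\log J+\tfrac12x\big)=(1-x)^2+O(s)\ge\tfrac1{40}.
$$
Since $\tau\to\infty$, it follows that $J\to\infty$ on each $\gamma_{R'}$. By Fatou's lemma,
$$
\log\frac{\gamma_R(t)}{\gamma_*(t)}=\int_{R_*}^RJ\,dR'\longrightarrow\infty .
$$
This contradicts (3.8). So $T(R)<T_*$, and $r_R\ge\gamma_*(T(R))>0$.

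By Lemma 3.7, the solution is bounded on $\mathcal D_R$. By Lemma 3.8(b), $x$ is unbounded there. Wherever $X\ge1$ we have $x\ge1>y$, $U>5$ and $E_-X\le4+C\delta$, so
$$
2r\partial_rX=(1+x)U-(1+y)E_-X>0 .
$$
Thus, on any slice where $X$ reaches $1$, its maximum is attained on $\gamma_R$. It follows that $x$ is unbounded on $\gamma_R$, and by (3.3) it tends to $+\infty$ there. The claims about $\partial_rp$ and $\partial_r\xi$ follow from (3.6).

(b) Fix $t_1<T_*$. For $R>R_*$ close to $R_*$, Lemma 2.4(b) gives $t_1<T(R)<T_*$. Moreover, $r_R\le\gamma_R(t_1)\to\gamma_*(t_1)$ as $R\downarrow R_*$. Now let $t_1\to T_*$.

(c) By Lemma 2.4(b), $\mathcal A$ is open in $\{t\ge0\}$. A past-directed causal curve starting in $\mathcal D_R$ stays in $\mathcal D_R$ until it reaches $t=0$. So $\mathcal A$ is a globally hyperbolic development.

Consider a point $(t_0,r_0)$, with $t_0>0$, of another spherically symmetric development. The causal past of this sphere is compact. Its outer boundary is an ingoing characteristic, which starts at some $R<R_1$. By local uniqueness, the two solutions agree on this past for $t<T(R)$, and that characteristic is $\gamma_R$.

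If $R\ge R_*$, the solution blows up at the end of $\gamma_R$, so $t_0<T(R)$. If $R<R_*$, then $\gamma_R$ ends at the center, inside $\mathcal D_{R_*}$, so $t_0\le T(R)$. In both cases $(t_0,r_0)\in\mathcal A$, and the two solutions agree there. ∎

### 3.5. Explicit Data

*Proof of Proposition 3.4.* For the data (1.2), formula (2.2) gives
$$
x=\frac{\lambda r^2}{1-r},\qquad y=\frac{\lambda r^2}{1+r}.
$$
Thus $0\le y\le x\le\frac32$ on $[0,R_1]$, and $1-R_1\simeq\lambda$. The $L^\infty$ bound follows, as do all the conditions of Definition 3.1 except those on $z$ and $Z$.

Put $x_1=D_+x$ and $x_2=D_+x_1$, and let primes denote $\partial_r$. By $D_+=2r\partial_r+D_-$ and Lemma 2.1,
$$
x_1=2rx'+2x^2-2y,\qquad x_2=2rx_1'+(6x-y-1)x_1-4x+2y+O(x^2).
$$
The chain rule gives
$$
U=\frac{2x_1}{(1+x)^3},\qquad V=\frac{2x_2}{(1+x)^4}-\frac{6x_1^2}{(1+x)^5}.
$$

Let $\ell=1-r$. For small $\ell$, uniformly in $\lambda$, we have
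$$x_1=\frac{2x}{\ell}\big(1+O(\ell)\big),\qquad x_2=\frac{8x}{\ell^2}\big(1+O(\ell)\big).$$
Hence
$$
z=\frac{4x}{\ell(1+x)^3}\big(1+O(\ell)\big),\qquad Z=\frac{8x}{\ell^2(1+x)^5}\big(2-x+O(\ell)\big).
$$
Since $x\le\frac32$, both are positive for $\ell\le\ell_0$, where $\ell_0$ is independent of $\lambda$.

For $\ell\ge\ell_0$ we expand in $\lambda$:
$$
\begin{aligned}
z&=2(2rx'+x-2y)+O(\lambda^2r^4),\\
Z&=2(4r^2x''+8rx'-2x-4ry'-2y)+O(\lambda^2r^4).
\end{aligned}
$$
We have $rx'\ge2x$, $r^2x''\ge2x$ and $ry'\le2y\le2x$. So the leading terms are at least $6x$ and $24x$, respectively. Since $x\ge\lambda r^2$, both $z/r^2$ and $Z/r^2$ are positive for small $\lambda$. ∎

*Proof of Corollary 3.5.* Extend the data of Proposition 3.4 to smooth isentropic data on $\mathbb R^3$ that equal $(1,0,\frac35)$ outside $B_2$. The data whose restriction to $\bar B_{R_1}$ lies in $\mathcal U$ form a $C^3$ neighborhood of this extension.

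For each such datum, the union of $\mathcal A$ with a short time slab of the local solution is a globally hyperbolic development. By Zorn's lemma it is contained in an MGHD. By Theorem 3.2, $(T_*,0)$ is a classical implosion on the boundary of that MGHD. A $C^3$ neighborhood is also a $C^k$ neighborhood for every $3\le k\le\infty$. Intersecting it with the isentropic data gives the last statement. ∎
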